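\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pee}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
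\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title[$K$-theory rings via Macdonald polynomials]
{The $K$-theory rings of Hilbert schemes via Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

The Hilbert scheme $\Xn$ of $n$ points on a smooth quasi-projective
complex surface $X$ is tied to symmetric functions in two ways. In
cohomology one meets Jack polynomials. Building on \cite{Na, Vas}, Li,
Qin and Wang \cite{LQW} considered the plane and the total space
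$X(\gamma)$ of $\cO_{\Pee^1}(-\gamma)$, with $\C^*$-actions that have
isolated fixed points on $\Xn$. They described the equivariant cohomology
ring, over $\C$, through a ring of symmetric functions whose idempotents
are normalized Jack polynomials, or pairs of them. From this they derived
an algorithm for the ordinary cup product on $X(\gamma)^{[n]}$. In
$K$-theory one meets Macdonald polynomials, which Haiman \cite{Ha1}
identified with the fibres of the Procesi bundle at the fixed points of
$(\C^2)^{[n]}$.

For surfaces without torus actions, the rational cohomology ring has been
described by Lehn and Sorger \cite{LS} when $K_X$ is numerically trivial,
and by Costello and Grojnowski \cite{CG} in terms of Dunkl--Cherednik
operators. Closed formulas for multiplication by the tautological
generators were found recently in \cite{LSh, Mo1}. These descriptions use
Heisenberg monomials, which form a basis only over $\Q$. Over $\Z$, the
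McKay correspondence \cite{BKR, Ha2} gives an isomorphism of groups
$\Psi\colon K_{\fS_n}(X^n)\to K(\Xn)$, which is not multiplicative. The
product that it induces can be found by localization when a torus acts
with isolated fixed points (for the plane, see \cite{Bal}), and products
of tautological bundles were studied in \cite{Sc, Kr}.

The purpose of this paper is to determine this product for all classes on
all surfaces. Let any linear algebraic group $G$, possibly trivial, act
on $X$. We prove in Theorem~\ref{thm:ring} that the ring $K_G(\Xn)$, with
integer coefficients and without localization, is
$K_{G\times\fS_n}(X^n)$ with the product
\begin{equation*}
a\star b=\sum_{\nu\vdash n}(-1)^{n-\ell(\nu)}
\Ind\,\Delta_{\nu*}\Big(\big(\cM_{\nu_1}\boxtimes\cdots\boxtimes
\cM_{\nu_{\ell(\nu)}}\big)\otimes\Delta_\nu^*a\otimes\Delta_\nu^*b
\Big)^{\fS_\nu\times\fS_\nu}.
\end{equation*}
Here $\Delta_\nu$ is the partial diagonal of type $\nu$, and $\cM_m$ is
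the vector bundle on $X$ associated with a representation of
$GL_2\times\fS_m^3$. The character of this representation is given by a
closed formula in Macdonald polynomials. The rings of
\cite[Theorems 3.2 and 3.4]{LQW} are limits of the cases $X=\C^2$ and
$X=X(\gamma)$ (Remark~\ref{rem:jack}). For $X(\gamma)$ we also obtain one
generating function for the whole integral, non-equivariant
multiplication table (Theorem~\ref{thm:gamma}).

An essential part of the result is that the $\cM_m$ are actual bundles
and not merely virtual ones. Up to a sign twist, their characters are the
functions of Hausel, Letellier and Rodriguez-Villegas \cite{HLV1} for a
sphere with three punctures. Our argument applies to any genus and any
number of punctures. It shows that these functions are Schur positive in
every alphabet and in $(q,t)$ (Theorem~\ref{thm:positive}). In particular
$\HH_{\boldsymbol\mu}(-z,w)$ has nonnegative integer coefficients, as
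conjectured in \cite[Conjecture 1.2.1]{HLV1} and, without punctures, in
\cite{HV}. Polynomiality and integrality were proved by Mellit
\cite{Me1}, and positivity of certain one-variable specializations
follows from \cite{HLV2, Me2}. We are not aware of an earlier proof of
positivity in both variables.

The method is to view the kernel of the tensor product as a perverse
coherent sheaf on a power of $X$, natural for \'etale maps of surfaces,
and to find its composition factors. Perverse coherent sheaves are due to
Deligne and to Arinkin and Bezrukavnikov \cite{AB}. Our
Proposition~\ref{prop:JH} is modelled on their finite length theorem for
group actions with finitely many orbits (see \cite{Dum} for symplectic
singularities). What is special here is that the closures of the strata
are smooth, so the composition factors are shifted vector bundles.
Lemma~\ref{lem:quotient} is in the spirit of the theory of natural
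bundles \cite{PT}. The use of disjoint unions of planes follows
\cite{EGL}, and the plethystic exponential arises as in Okounkov's lemma
on factorizable sheaves \cite[\S5.3]{Ok}, which produces virtual classes.

Two related statements are not proved here. One is the conjecture of
\cite{HLV1} that $\HH_{\boldsymbol\mu}$ is the mixed Hodge polynomial of
a character variety. The other is the positivity of the cup product in
the Heisenberg basis, that is, the Goulden--Jackson conjectures and their
refinements in \cite{Mo2}. That positivity concerns power sums, whereas
ours concerns Schur functions.

\section{\bf Natural complexes on powers of surfaces}

\subsection{Families of surfaces}
\par
$\,$

We work over $\C$. Fix $n,k\ge1$, and regard
$N=\{1,\dots,k\}\times\{1,\dots,n\}$ as an array with $k$ rows. The group
$\Gamma=\fS_n^k$ permutes the entries within each row. A set partition
$P$ of $N$ is {\em balanced} if each block $I\in P$ meets all the rows in
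the same number $n_I$ of elements. All set partitions below are balanced.
We write $|P|$ for the number of blocks and put $c(P)=n-|P|$.

A {\em family} is a smooth morphism $X\to B$ of relative dimension two
between smooth quasi-projective schemes of pure dimension. The fibres may
be disconnected, and powers of $X$ are taken over $B$. Let
$\Delta_P\colon X^P\to X^N$ be the partial diagonal, and let
$X^P_\circ\subset X^P$ be the locus of pairwise distinct points. Put
\[
W=\bigcup_P X^P=\bigsqcup_P X^P_\circ\subset X^N .
\]
This is the locus where the $k$ rows define the same $0$-cycle. We have
$\dim X^P=\dim W-2c(P)$.

An {\em arrow} $u=(f,\sigma)$ from $X'\to B'$ to $X\to B$ consists of an
element $\sigma\in\Gamma$ and a morphism $f\colon X'\to X$ over a
morphism $B'\to B$, such that $X'\to X\times_BB'$ is \'etale. Let
$U_f\subset X'^N$ be the set of tuples for which $f(x_i)=f(x_j)$ implies
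$x_i=x_j$. It is open, since the diagonal of an \'etale map is open. The
arrow induces a map $u\colon U_f\to X^N$ with $u(x)_{\sigma(i)}=f(x_i)$.

\begin{definition}
A {\em natural complex} $\cF$ consists of an object
$\cF_X\in D^b(\mathrm{Coh}\,X^N)$ with cohomology supported on $W$ for
each family, and an isomorphism $Lu^*\cF_X\cong\cF_{X'}|_{U_f}$ for each
arrow, compatibly with composition. A morphism of natural complexes is a
collection of morphisms commuting with these isomorphisms. A {\em natural
sheaf} is a natural complex concentrated in degree zero.
\end{definition}

\begin{lemma}\label{lem:abelian}
The cohomology sheaves of a natural complex are natural sheaves. So are
the kernel and cokernel of a morphism of natural sheaves. A natural
complex vanishes if it vanishes for $X=\C^2$.
\end{lemma}

\begin{proof}
Let $x\in X^N$ be a closed point, and choose an affine open
$X'\subset X$ containing all the $x_i$. Choose two functions on $X'$
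which separate the distinct $x_i$ and are coordinates on the fibre at
each of them. After shrinking $X'$, they define an arrow from $X'\to B$
to $\C^2\to\mathrm{pt}$ with $x\in U_f$. So near $x$ every natural complex
or morphism is pulled back from $(\C^2)^N$ along an \'etale map to
$(\C^2)^N\times B$. This gives the last claim. It also shows that the
sheaves in question are flat over $B$, so their formation commutes with
every $Lu^*$.
\end{proof}

Let $K_{\rm nat}$ be the Grothendieck group of natural sheaves, and put
$[\cF]=\sum_i(-1)^i[\cH^i\cF]\in K_{\rm nat}$. If a linear algebraic
group $G$ acts on a surface $X$, then the action and the projection are
arrows from $G\times X\to G$ to $X\to\mathrm{pt}$. Hence natural sheaves
and their morphisms are $G\times\Gamma$-equivariant on $X^N$.

\subsection{Distinguished natural sheaves}
\par
$\,$

Let $\Gamma_P\subset\Gamma$ be the stabilizer of $P$, and put
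$G_P=GL_2^P\rtimes\Gamma_P$. The tangent frames at the $|P|$ points form
a principal $GL_2^P$-bundle over $X^P$. So a finite-dimensional
representation $R$ of $G_P$ has an associated $\Gamma_P$-equivariant
vector bundle $E_R$ on $X^P$. We obtain a natural sheaf
\[
\cS(P,R)=\Ind_{\Gamma_P}^{\Gamma}\Delta_{P*}E_R .
\]

Let $O_P=P\times\C^2$ be a disjoint union of planes, one for each block.
Let $o\in(O_P)^P_\circ\subset(O_P)^N$ be the tuple of their origins, and
let $A_P$ be the connected component of $(O_P)^N$ containing $o$. The
group $G_P$ acts by arrows, an element of $\Gamma_P$ permuting $N$ and
the planes simultaneously. It fixes $o$ and acts linearly on $A_P$. By
the {\em scalars} we mean the diagonal central subgroup $\C^*\subset G_P$.

\begin{lemma}\label{lem:quotient}
Let $\cG$ be a natural sheaf.

{\rm(i)} The support of $\cG_X$ is the union of the $X^P$ over a set of
partitions $P$ which does not depend on the family.

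{\rm(ii)} For $P$ in this set, there are a representation $R\ne0$ of
$G_P$ and a morphism of natural sheaves $\cG\to\cS(P,R)$ which is
surjective along $X^{P'}_\circ$ for all $P'\in\Gamma P$.
\end{lemma}

\begin{proof}
Fix any $P$ and write $O=O_P$. The fibre $V$ of $\cG_O$ at $o$ is a
representation of $G_P$.

Let $x=(x_I)_{I\in P}$ be a section of $X^P_\circ\to B$. A {\em chart} at
$x$ consists of a family $X'\to B$, a section $x'$ of $X'^P\to B$, and
\'etale $B$-morphisms $X'\to X$ and $X'\to O\times B$ taking $x'$ to $x$
and to $o$. Charts exist Zariski locally on $B$: take the disjoint union
of coordinate neighbourhoods of the $x_I$, with coordinates vanishing
along $x_I$. A chart gives isomorphisms
\begin{equation}\label{chart}
x^*\cG_X\cong V\otimes\cO_B,\qquad x^*E_R\cong R\otimes\cO_B,
\end{equation}
the first by naturality and the second by the coordinate frames. Both
commute with base change. In particular, the fibre of $\cG_X$ at every
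closed point of $X^P_\circ$ is isomorphic to $V$. This proves (i).

Suppose $V\neq0$, and let $V=\bigoplus V_j$ be its weight decomposition
under the scalars. Let $R$ be the nonzero summand of largest weight, and
let $\pi\colon V\to R$ be the projection, which is $G_P$-equivariant. At
a closed point $x\in X^P_\circ$, a chart and $\pi$ give a surjection of
fibres
\begin{equation}\label{fibremap}
\cG_X(x)\longrightarrow E_R(x).
\end{equation}
We claim that it does not depend on the chart.

To compare two charts we may take $B$ to be a point and replace $X$ by an
open subset of their fibre product. The charts are then \'etale maps
$\varphi,\psi\colon X\to O$ under which the $x_I$ are the only preimages
of the origins. The first isomorphisms in \eqref{chart} differ by some
$A\in GL(V)$, and the second by $h=d\psi\circ d\varphi^{-1}\in GL_2^P$.
We must show that $\pi A=h\pi$. Consider the deformation of $X$ to the
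normal cone of $\{x_I\}$, which is a family over the affine line with
coordinate $s$. The maps $s^{-1}\varphi$ and $s^{-1}\psi$ extend to
charts on this family, equal to $d\varphi$ and $d\psi$ at $s=0$.
Therefore $s\mapsto s^{-1}As$, where $s$ acts on $V$ as a scalar of
$G_P$, extends regularly to $s=0$ with value $h$. Conjugation multiplies
the component $V_j\to V_i$ of $A$ by $s^{j-i}$. So this component
vanishes for $i>j$ and equals that of $h$ for $i=j$. This gives
$\pi A=h\pi$.

Apply \eqref{chart} to the base change of $X$ to $X^P_\circ$, with its
tautological section. It shows that the maps \eqref{fibremap} form a
surjection of vector bundles $\Delta_P^*\cG_X\to E_R$ on $X^P_\circ$. The
complement of $X^P_\circ$ has codimension at least two in the smooth
scheme $X^P$, and $E_R$ is locally free. So this map extends uniquely to
$X^P$. An arrow with $\sigma\in\Gamma_P$ takes charts to charts. Hence
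the map commutes with such arrows on $X^P_\circ$, and by density on
$X^P$. Inducing from $\Gamma_P$ to $\Gamma$ proves (ii).
\end{proof}

For a natural complex $\cF$ and a partition $Q$, put
\[
\chi_Q(\cF)=\sum_i(-1)^i\,[H^i(A_Q,\cF_{O_Q})].
\]
The weight spaces of the scalars in these representations are
finite-dimensional and vanish for large weights. We regard $\chi_Q$ as a
homomorphism from $K_{\rm nat}$ to the corresponding completion of the
representation ring of $G_Q$. Below, a sum over $[P]$ runs over
representatives of the $\Gamma$-orbits of partitions.

\begin{lemma}\label{lem:independent}
Let $\xi=\sum_{[P]}[\cS(P,D_P)]$, where the $D_P$ are virtual
representations, not all zero. If $Q$ has the largest number of blocks
among the partitions with $D_Q\ne0$, then $\chi_Q(\xi)\ne0$.
\end{lemma}

\begin{proof}
The diagonal $(O_Q)^P$ meets $A_Q$ only if $P$ refines $Q$. Hence
$\chi_Q(\xi)$ is the product of $D_Q$ and the class of the coordinate
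ring of $(\C^2)^Q$. This class is $1$ plus terms of negative weight, so
it is invertible.
\end{proof}

\subsection{Perverse natural complexes}
\par
$\,$

For a coherent sheaf $\cG$ supported on $W$, put
$\cd\cG=\dim W-\dim\Supp\cG$, with $\cd0=\infty$. By
Lemma~\ref{lem:quotient}(i), for a nonzero natural sheaf this number is
even, and it is the same for all nonempty families. Define
\[
\DD\cF=R\mathcal Hom(\cF,\cO_{X^N})[2(k-1)n],
\]
the shift being the codimension of $W$. We call a natural complex $\cF$
{\em perverse} if
\begin{equation}\label{perverse}
\cd\cH^i(\cF)\ge2i\quad\text{and}\quad\cd\cH^i(\DD\cF)\ge2i
\qquad\text{for all }i.
\end{equation}
If $E$ is a vector bundle on $X^P$, then $\DD(\Delta_{P*}E[-c(P)])$ has
the form $\Delta_{P*}E'[-c(P)]$ for a vector bundle $E'$. Hence
$\cS(P,R)[-c(P)]$ is perverse.

\begin{proposition}\label{prop:JH}
Every perverse natural complex $\cF$ is a finite iterated extension of
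complexes $\cS(P,R)[-c(P)]$. In particular,
\begin{equation}\label{JH}
[\cF]=\sum_{[P]}(-1)^{c(P)}[\cS(P,R_P)]\quad\text{in }K_{\rm nat},
\end{equation}
where the $R_P$ are actual representations, unique up to isomorphism.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:independent}, as $G_P$ is
reductive. Assume $\cF\ne0$.

{\em Step 1: there is an $i$ with $\cd\cH^i(\cF)=2i$.} Take $X=\C^2$. Let
$\eta$ be the generic point of an irreducible component of the support of
$\cF$, of dimension $\dim W-d$. Choose $i$ with $\cH^i(\cF)_\eta\ne0$.
All the cohomology of $\cF_\eta$ has finite length, so local duality
gives $\cH^{d-i}(\DD\cF)_\eta\neq0$. By \eqref{perverse} we have
$d\ge\cd\cH^i(\cF)\ge2i$ and $d\ge2(d-i)$. Hence all these inequalities
are equalities.

Let $c$ be the largest such $i$. Since $\cd$ takes even values,
\begin{equation}\label{strict}
\cd\cH^i(\cF)\ge2i+2\qquad\text{for }i>c.
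\end{equation}
Choose $P$ with $c(P)=c$ and $X^P\subset\Supp\cH^c(\cF)$.
Lemma~\ref{lem:quotient} gives a natural morphism
$\theta\colon\cH^c(\cF)\to\cS=\cS(P,R)$ with $R\ne0$ and
$\cd(\operatorname{coker}\theta)\ge2c+2$.

{\em Step 2: lifting $\theta$.} If $\cd\cG\ge2j$, then $\Supp\cG$ meets
each $X^{P'}$, $P'\in\Gamma P$, in codimension at least $2(j-c)$. The
sheaf $\cS$ is a direct sum of vector bundles on these smooth schemes.
The characterization of depth by $\Ext$, together with the
local-to-global spectral sequence, gives on every open subset of $X^N$
\begin{equation}\label{depth}
\Ext^m(\cG,\cS)=0\qquad\text{for }m<\max\{0,\,2(j-c)\}.
\end{equation}
For $i>c$ and $e\le1$ we have $i-c+e<2(i+1-c)$. So \eqref{strict} and
\eqref{depth} imply $\Hom(\tau_{>c}\cF,\cS[e-c])=0$ for $e=0,1$.
Therefore
\[
\Hom(\cF,\cS[-c])=\Hom(\tau_{\le c}\cF,\cS[-c])=\Hom(\cH^c(\cF),\cS)
\]
on every open subset. Thus $\theta$ lifts uniquely to
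$\cF_X\to\cS_X[-c]$ for each family. By uniqueness on the sets $U_f$, the
lifts commute with arrows.

{\em Step 3: the fibre of the lift.} For each family choose a
distinguished triangle
\begin{equation}\label{triangle}
\cF'_X\longrightarrow\cF_X\longrightarrow\cS_X[-c]
\longrightarrow\cF'_X[1].
\end{equation}
Then $\cH^i(\cF')=\cH^i(\cF)$ for $i\ne c,c+1$, and
$\cH^c(\cF')=\ker\theta$. The sheaf $\cH^{c+1}(\cF')$ is an extension of
$\cH^{c+1}(\cF)$ by $\operatorname{coker}\theta$. So $\cF'$ satisfies the
first condition in \eqref{perverse}. The second follows from the exact
sequence
\[
\cH^i(\DD\cF)\longrightarrow\cH^i(\DD\cF')\longrightarrow
\cH^{i+1}(\DD(\cS[-c])).
\]
Since $i-c-1<\max\{0,2(i-c)\}$ for all $i$, the first condition and
\eqref{depth} give $\Hom(\cF',\cS[-c-1])=0$ on every open subset. For
each arrow, the structure isomorphisms of $\cF$ and $\cS$ therefore
extend {\em uniquely} to an isomorphism of the triangles
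\eqref{triangle}. By uniqueness these extensions respect composition. So
$\cF'$ is a perverse natural complex, and all maps in \eqref{triangle}
are natural.

{\em Step 4: induction.} For $X=\C^2$, let $l_i(\cF)$ be the sum of the
lengths of $\cH^i(\cF)$ at the generic points of the $X^Q$ with $c(Q)=i$.
It is finite by \eqref{perverse}. We have $l_i(\cF')=l_i(\cF)$ for $i<c$,
and $l_c(\cF')<l_c(\cF)$. So the vector $(l_0,\dots,l_{n-1})$ decreases
lexicographically, and after finitely many steps we reach the zero
complex. The long exact sequences of the triangles \eqref{triangle} give
\eqref{JH}.
\end{proof}

\section{\bf Procesi bundles, equivariant $K$-theory and Macdonald
polynomials}

\subsection{Products of Procesi bundles}
\par
$\,$

Let $X_n=(\Xn\times_{S^nX}X^n)_{\rm red}$ be the isospectral Hilbert
scheme, with projections $\rho\colon X_n\to\Xn$ and $p\colon X_n\to X^n$.
Haiman \cite{Ha1} proved that $X_n$ is Gorenstein and that $\rho$ is
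finite and flat of degree $n!$. So $\cP=\rho_*\cO_{X_n}$ is a vector
bundle, the Procesi bundle, and $\rho^!\cO$ is a line bundle with
$\rho_*\rho^!\cO=\cP^\vee$. Let $\cO(1)$ be the determinant of the
tautological bundle $\cO_X^{[n]}$. For a family we use the relative
versions of all these objects.

Let $Y$ be the fibre product of $k$ copies of $X_n$ over $\Xn$. It has a
projective $\Gamma$-equivariant map $\phi\colon Y\to X^N$ with image $W$.
Fix $g\ge0$. For $r\in\Z^g$ put
\begin{equation}\label{kernel}
\cE^r=\bigotimes_{i=1}^g\big(\cO(1)\otimes\Omega^{n-r_i}_{\Xn/B}\big),
\qquad
\cK_n^r=R\phi_*\big(\pr_1^*\rho^!\cO\otimes\cE^r|_Y\big).
\end{equation}
The ring structure uses only $g=0$ and $k=3$.

\begin{proposition}\label{prop:perverse}
Each $\cK^r_n$ is a perverse natural complex.
\end{proposition}

\begin{proof}
Let $(f,\sigma)$ be an arrow. If $f$ is injective on the support of a
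finite subscheme $\xi$ of a fibre of $X'$, then it maps $\xi$
isomorphically onto its image. On the open set of such $\xi$, the map
$\xi\mapsto f(\xi)$ to $\Xn\times_BB'$ is \'etale. It identifies
$\phi^{-1}(U_f)\subset Y_{X'}$ with $Y_X\times_{X^N}U_f$, compatibly with
the bundles in \eqref{kernel}. In particular $Y$ is \'etale locally
$Y_{\C^2}\times B$, so it is flat over $B$. The base change isomorphisms
now make $\cK_n^r$ natural.

The fibre of $\phi$ over a point of $X^P_\circ$ is, as a set, a product
of punctual Hilbert schemes. By \cite{Bri} its dimension is
$\sum_{I\in P}(n_I-1)=c(P)$. Hence $\cd R^i\phi_*\cG\ge2i$ for every
coherent sheaf $\cG$ on $Y$. This gives the first condition in
\eqref{perverse}. The scheme $Y$ is finite and flat over $\Xn$, so it is
Cohen--Macaulay of dimension $\dim W$. By Grothendieck duality,
$\DD\cK^r_n$ is again $R\phi_*$ of a coherent sheaf in degree zero. This
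gives the second condition.
\end{proof}

Let $\sM_n^r$ be the representation $R_P$ in \eqref{JH} for
$\cF=\cK_n^r$ and the partition $P$ with a single block. It is a
representation of $GL_2\times\fS_n^k$. With $|r|=r_1+\dots+r_g$, put
\[
\cK_n=\bigoplus_r\cK_n^r[\,|r|\,],\qquad
\sC_n=\bigoplus_r\sM_n^r[\,|r|+1-n\,].
\]
These are finite sums, and we keep track of their grading by $r$. For a
block $I$, let $\sC_I$ be obtained from $\sC_{n_I}$ by transport of
structure along bijections of the rows of $I$ with $\{1,\dots,n_I\}$. The
group $G_P$ acts on $\sC_P=\bigotimes_{I\in P}\sC_I$, with Koszul signs
when blocks are permuted. Put
\begin{equation}\label{Ln}
\cL_n=\bigoplus_{[P]}\cS(P,\sC_P)=\bigoplus_P\Delta_{P*}E_{\sC_P}.
\end{equation}

\begin{proposition}\label{prop:factor}
The complex $\cK_n$ is an iterated extension of natural complexes whose
direct sum is $\cL_n$. In particular $[\cK_n]=[\cL_n]$ in $K_{\rm nat}$,
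for each value of $r$ separately.
\end{proposition}

\begin{proof}
The $r$-component of $\sC_P$ is a representation $\sC_P^r$ placed in the
single degree $c(P)-|r|$. Let $R_P^r$ be the representations \eqref{JH}
for $\cK_n^r$. We must show that $R_P^r\cong\sC_P^r$ for all $P$. For the
partition with one block this holds by definition. By
Lemma~\ref{lem:independent}, it is therefore enough to prove
$\chi_Q(\cK_n)=\chi_Q(\cL_n)$ for every $Q$ with at least two blocks. We
use induction on $n$.

For $X=O_Q$, the scheme $\phi^{-1}(A_Q)$ lies over the component
$\prod_{I\in Q}(\C^2)^{[n_I]}$ of $\Xn$. It is the product of the schemes
$Y$ for the factors. The sheaf $\rho^!\cO$ and the complexes $\cO(1)[n]$
and $\bigoplus_j\Omega^j[-j]$ are external products of the corresponding
objects on the factors. With Koszul signs, these identifications are
compatible with permuting the factors. So the K\"unneth formula gives a
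$G_Q$-equivariant isomorphism
\[
H^*(A_Q,\cK_n)\cong\bigotimes_{I\in Q}H^*\big((\C^2)^I,\cK_{n_I}\big).
\]
The same holds for $\cL$, because a partition refining $Q$ is a choice of
a partition of each block of $Q$.

An element of $G_Q$ permutes the tensor factors. Its supertrace is the
product, over the cycles of this permutation, of the supertrace of its
$j$-th power on one factor of the cycle, where $j$ is the length of the
cycle. Here supertraces are formal series which record the scalar weight
and $r$. Since every $n_I<n$, the supertraces on the factors agree for
$\cK$ and $\cL$ by induction.
\end{proof}

\subsection{The case of the plane}
\par
$\,$

Let $q,t$ be the characters of the diagonal torus $T\subset GL_2$ on the
coordinate functions of $\C^2$. Thus the representation with character
$q+t$ has associated bundle $\Omega^1_X$. The Frobenius characteristic
$\Frob$ of a representation of $GL_2\times\fS_n^k$ is a symmetric
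function in $k$ alphabets $x_1,\dots,x_k$, with coefficients the
$T$-characters of the multiplicity spaces. For complexes we take
alternating sums, and we record the grading by
$v^r=v_1^{r_1}\cdots v_g^{r_g}$.

Square brackets denote plethystic substitution. We put
$\Exp F=\exp\sum_{j\ge1}p_j[F]/j$, where $p_j$ raises all variables,
including $q,t,v_i$, to the $j$-th power. The inverse of $\Exp$ is
$\Log$. Let $\omega$ be the involution $s_\mu\mapsto s_{\mu'}$ in the
first alphabet, so that $F[-x_1]=(-1)^n\omega F$ in degree $n$.

Let $\widetilde H_\lambda(x;q,t)$ be the modified Macdonald polynomial,
and let $a,l$ denote the arm and leg of a cell. Following
\cite{HLV1, Me1}, define
\begin{gather}
\mathbf Z=\sum_\lambda\ \prod_{\square\in\lambda}
\frac{\prod_{i=1}^g(q^{a+1}-v_it^l)(q^a-v_i^{-1}t^{l+1})}
{(q^{a+1}-t^l)(q^a-t^{l+1})}\ \prod_{j=1}^k\widetilde H_\lambda(x_j;q,t),
\label{Z}\\
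\HH=\sum_{n\ge1}\HH_n=(q-1)(1-t)\Log\mathbf Z,\label{H}
\end{gather}
where $\HH_n$ has degree $n$ in each alphabet. For a $k$-tuple
$\boldsymbol\mu$ of partitions of $n$, the function
$\HH_{\boldsymbol\mu}(z,w)$ of \cite{HLV1} is the coefficient of
$\prod_jm_{\mu^j}(x_j)$ in $\HH_n$ at $q=z^2$, $t=w^2$, $v_i=zw$. Under
this substitution the numerator in \eqref{Z} becomes
$(z^{2a+1}-w^{2l+1})^{2g}$.

We use the following facts about the $T$-fixed point of $(\C^2)^{[n]}$
indexed by $\lambda$ (see \cite{Ha1} and \cite[\S3]{Ha2}). Its cotangent
weights are $q^{a+1}t^{-l}$ and $q^{-a}t^{l+1}$ for $\square\in\lambda$.
The fibre of $\cO(1)$ is $T_\lambda=\prod q^at^l$. The fibre of $\cP$ has
characteristic $\widetilde H_\lambda(x;q,t)$, and that of $\cP^\vee$ has
characteristic $(-1)^nT_\lambda^{-1}\widetilde H_\lambda[-x;q,t]$.
Equivariant Euler characteristics on $(\C^2)^{[n]}$ are given by the
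Atiyah--Bott formula.

\begin{theorem}\label{thm:positive}
For all $g\ge0$, $k\ge1$ and $n\ge1$,
\begin{equation}\label{character}
\omega\HH_n=\sum_r(-v)^r\Frob\sM_n^r .
\end{equation}
Consequently $\HH_n$ is a finite linear combination, with nonnegative
integer coefficients, of the products
\[
(-v)^r\,s_\kappa(q,t)\,s_{\mu^1}(x_1)\cdots s_{\mu^k}(x_k),
\]
where $\kappa$ is a partition with at most two parts. Moreover
$\HH_{\boldsymbol\mu}(-z,w)$ is a polynomial with nonnegative integer
coefficients.
\end{theorem}

\begin{proof}
Take $X=\C^2$. We compute the Euler characteristics of $\cK_n$ and
$\cL_n$ on $X^N$, with the value $1$ for $n=0$.

The cohomology of $\cK_n^r$ is that of
$\cP^\vee\otimes\cP^{\otimes(k-1)}\otimes\cE^r$ on $\Xn$. At the fixed
point $\lambda$, the character of
$\sum_j(-v_i)^{n-j}\,\cO(1)\otimes\Omega^j$ is
\begin{multline*}
\prod_{\square\in\lambda}(-v_i)q^at^l
(1-v_i^{-1}q^{a+1}t^{-l})(1-v_i^{-1}q^{-a}t^{l+1})\\
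=\prod_{\square\in\lambda}(q^{a+1}-v_it^l)(q^a-v_i^{-1}t^{l+1}).
\end{multline*}
The Atiyah--Bott denominator is
$(-1)^nT_\lambda^{-1}\prod(q^{a+1}-t^l)(q^a-t^{l+1})$. Its factor
$(-1)^nT_\lambda^{-1}$ cancels the one coming from $\cP^\vee$. Hence
\[
\sum_{n\ge0}\Frob H^*(X^N,\cK_n)=\mathbf Z[-x_1,x_2,\dots,x_k].
\]

By \eqref{Ln}, the sum $\bigoplus_nH^*(X^N,\cL_n)$ is the free
graded-commutative algebra, for the induction product, on
$\bigoplus_m\sC_m\otimes\cO(\C^2)$. Its characteristic is therefore
\[
\Exp\Big(\frac{\sum_m\Frob\sC_m}{(1-q)(1-t)}\Big).
\]
The two series are equal by Proposition~\ref{prop:factor}. Comparing with
\eqref{H}, we get
\begin{equation}\label{FrobC}
\Frob\sC_n=-\HH_n[-x_1,x_2,\dots,x_k]=(-1)^{n-1}\omega\HH_n .
\end{equation}
By the definition of $\sC_n$, this is \eqref{character}.

The $\sM_n^r$ are actual representations, so it remains only to exclude
negative powers. The denominators in \eqref{Z} do not vanish identically
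at $q=0$. So the coefficients of $\mathbf Z$, and hence those of $\HH$,
lie in $\Q(t)[v^{\pm1}][[q]]$. Thus only polynomial representations of
$GL_2$ occur. After the substitution defining $\HH_{\boldsymbol\mu}$, the
same argument excludes negative powers of $z$ and of $w$. Finally,
$z\mapsto-z$ turns $(-v)^r$ into $(zw)^{|r|}$, and Schur functions have
nonnegative monomial coefficients.
\end{proof}

\subsection{The case of an arbitrary surface}
\par
$\,$

From now on $g=0$ and $k=3$. By Theorem~\ref{thm:positive}, $\sM_m$ is
the representation of $GL_2\times\fS_m^3$ with characteristic
$\omega\HH_m$. Let $X$ be a smooth quasi-projective surface with an
action of a linear algebraic group $G$, and let $\cM_m$ be the vector
bundle on $X$ associated with $\sM_m$.

For a partition $\nu\vdash n$ of length $\ell$, let
$\Delta_\nu\colon X^\ell\to X^n$ repeat the $i$-th point $\nu_i$ times.
Let $\fS_\nu=\prod_i\fS_{\nu_i}$, let $\Aut\nu\subset\fS_\ell$ be the
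group permuting equal parts, and put
$\fN_\nu=\fS_\nu\rtimes\Aut\nu\subset\fS_n$. The group
$\Gamma_\nu=\fS_\nu^3\rtimes\Aut\nu$ acts on
\[
\cM_\nu=\cM_{\nu_1}\boxtimes\cdots\boxtimes\cM_{\nu_\ell}.
\]
Here $\Aut\nu$ permutes the factors, and interchanging two factors
$\cM_m$ carries the sign $(-1)^{m-1}$. The group $\Gamma_\nu$ has three
projections onto $\fN_\nu$. For $a,b\in K_{G\times\fS_n}(X^n)$ define
\begin{equation}\label{star}
a\star b=\sum_{\nu\vdash n}(-1)^{n-\ell(\nu)}\,
\Ind_{\fN_\nu}^{\fS_n}\Delta_{\nu*}
\big(\cM_\nu\otimes\Delta_\nu^*a\otimes\Delta_\nu^*b
\big)^{\fS_\nu\times\fS_\nu}.
\end{equation}
In this formula $\Gamma_\nu$ acts on $\Delta_\nu^*a$ and $\Delta_\nu^*b$
through the second and third projections. Invariants are taken under the
kernel of the first projection.

We use the McKay correspondence of \cite{BKR, Ha2} in the following form
(see \cite{Sc} and \cite[\S2]{Kr}): for every smooth quasi-projective
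surface, the functor
\[
\Psi\colon D^b_{\fS_n}(X^n)\longrightarrow D^b(\Xn),\qquad
\Psi(F)=(\rho_*Lp^*F)^{\fS_n},
\]
is an equivalence.

\begin{theorem}\label{thm:ring}
For every smooth quasi-projective complex surface $X$, every linear
algebraic group $G$ acting on $X$, and every $n\ge1$, the functor $\Psi$
induces an isomorphism of rings
\[
\big(K_{G\times\fS_n}(X^n),\,\star\big)\cong\big(K_G(\Xn),\,\otimes\big).
\]
\end{theorem}

\begin{proof}
The inverse of $\Psi$ is its right adjoint
$\Theta=Rp_*(\rho^!\cO\otimes\rho^*(-))$. The two functors and the
adjunction are also defined $G$-equivariantly. The unit and counit remain
isomorphisms, since this can be checked after forgetting $G$. So $\Psi$
and $\Theta$ induce mutually inverse maps of equivariant $K$-groups.

Let $p_1,p_2,p_3\colon X^N\to X^n$ be the projections to the three rows.
Flat base change along $\rho$ and the projection formula give
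\begin{equation}\label{convolution}
\Theta(\Psi a\otimes\Psi b)
=p_{1*}\big(\cK_n\otimes p_2^*a\otimes p_3^*b\big)^{\fS_n\times\fS_n}.
\end{equation}
The map $p_1$ is finite on $W$. So the right side depends only on the
class of $\cK_n$ in the Grothendieck group of
$G\times\Gamma$-equivariant sheaves supported on $W$. By
Proposition~\ref{prop:factor} we may replace $\cK_n$ by $\cL_n$.

The $\Gamma$-orbits of balanced partitions are indexed by $\nu\vdash n$,
and the stabilizer of the standard representative is $\Gamma_\nu$. The
corresponding summand of $\cL_n$ is
\[
\Ind_{\Gamma_\nu}^\Gamma(\Delta_\nu,\Delta_\nu,\Delta_\nu)_*
\cM_\nu\,[\ell(\nu)-n].
\]
The sign in the definition of $\cM_\nu$ is the Koszul sign for the
complexes $\cM_m[1-m]$. The group $\Gamma_\nu$ meets
$1\times\fS_n\times\fS_n$ in $\fS_\nu\times\fS_\nu$, and its image in the
first factor of $\Gamma$ is $\fN_\nu$. Hence
\[
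\big(\Ind_{\Gamma_\nu}^\Gamma F\big)^{\fS_n\times\fS_n}
=\Ind_{\fN_\nu}^{\fS_n}\big(F^{\fS_\nu\times\fS_\nu}\big)
\]
for every $\Gamma_\nu$-equivariant sheaf $F$ on the first copy of $X^n$.
With the projection formula, this turns \eqref{convolution} into
\eqref{star}.
\end{proof}

\begin{example}
Write products of Schur functions in the order $x_1,x_2,x_3$. The
representation $\sM_1$ is trivial, so the term $\nu=(1^n)$ in
\eqref{star} is $a\otimes b$. The next two characteristics are
\begin{align*}
\Frob\sM_2&=s_2\,s_{11}\,s_{11},\\
\Frob\sM_3&=(q+t)\,s_3\,s_{111}\,s_{111}+s_{21}\,s_{111}\,s_{111}
+s_3\,s_{21}\,s_{111}+s_3\,s_{111}\,s_{21}.
\end{align*}
For $n=2$ we get $a\star b=a\otimes b-\Delta_*(a^-\otimes b^-)$, where
$a^-\in K_G(X)$ is the multiplicity of the sign representation in
$\Delta^*a$.
\end{example}

\begin{remark}
Let $X$ be projective and $G$ trivial. The proof uses only identities
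between classes of kernels, and these pass to topological $K$-theory as
in \cite[\S10]{BKR}. So \eqref{star} also describes the ring
$K^*_{\rm top}(\Xn)$, which the Chern character identifies rationally
with $H^*(\Xn,\Q)$.
\end{remark}

\begin{remark}\label{rem:jack}
We explain how the rings of \cite{LQW} are recovered. For $X=\C^2$ and
$G=T$, restriction to the origin identifies $K_{T\times\fS_n}(X^n)$ with
the symmetric functions of degree $n$ over $\Z[q^{\pm1},t^{\pm1}]$. The
fibre of $\Psi a$ at the fixed point $\lambda$ is the Hall pairing
$\langle\widetilde H_\lambda,a\rangle$. These functionals are therefore
the characters of $\star$. Put $q=e^{-\alpha\hbar}$ and $t=e^{\hbar}$
with $\alpha>0$. The Jack limit of Macdonald polynomials
\cite[VI.10]{Mac} reads
\[
\lim_{\hbar\to0}\Big\langle\widetilde H_\lambda,\
\hbar^{\ell(\mu)-n}\prod_i\alpha\mu_i\,p_{\mu_i}\Big\rangle
=\Big\langle J_\lambda^{(\alpha)},\,\prod_ip_{\mu_i}\Big\rangle_\alpha ,
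\]
with the Jack scalar product on the right. So in this rescaled basis
$\star$ tends to the product whose idempotents are
$J^{(\alpha)}_\lambda/\langle J^{(\alpha)}_\lambda,
J^{(\alpha)}_\lambda\rangle_\alpha=P^{(\alpha)}_\lambda/c'_\lambda$. Up
to the scaling of the torus weights, this is the ring of
\cite[Theorem 3.2]{LQW}. For $X(\gamma)$ one restricts to the two fixed
points. The characters are then the pairings with
$\widetilde H_{\lambda^1}\otimes\widetilde H_{\lambda^2}$, each factor
taken at the cotangent weights of its fixed point. The same limit gives
the ring of \cite[Theorem 3.4]{LQW}.
\end{remark}

\subsection{The case of the line bundles over $\Pee^1$}
\par
$\,$

Let $X=X(\gamma)$ with $\gamma\ge1$, and let $G$ be trivial. Let $\Sigma$
be the zero section and $L$ the pull-back of $\cO_{\Pee^1}(1)$. Let
$\boldsymbol\lambda=(\lambda^1,\lambda^2)$ be a pair of partitions of
sizes $n_1+n_2=n$, and let $V_{\lambda^i}$ be the irreducible
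representations of the symmetric groups. Put
\[
e_{\boldsymbol\lambda}=\Ind_{\fS_{n_1}\times\fS_{n_2}}^{\fS_n}
(V_{\lambda^1}\otimes\cO)\boxtimes(V_{\lambda^2}\otimes L^{\boxtimes n_2}).
\]
On $(\Pee^1)^n$ these bundles form a full $\fS_n$-equivariant exceptional
collection (see \cite{KS}). By homotopy invariance, the vector bundles
$\cP_{\boldsymbol\lambda}=\Psi(e_{\boldsymbol\lambda})$ form a $\Z$-basis
of $K(\Xn)$. Define integers $C$ by
\[
[\cP_{\boldsymbol\lambda}\otimes\cP_{\boldsymbol\mu}]
=\sum_{\boldsymbol\nu}C_{\boldsymbol\lambda\boldsymbol\mu}^{\boldsymbol\nu}
\,[\cP_{\boldsymbol\nu}].
\]
For $i=1,2,3$ take two alphabets $x_i',x_i''$, and write
$s^{(i)}_{\boldsymbol\lambda}=s_{\lambda^1}(x_i')s_{\lambda^2}(x_i'')$.
With one more variable $y$, put
\[
\Phi=\frac{\HH\big[(q-1)(x_1''y^{-1}-x_1'y^{-2}),\
x_2'+x_2''y,\ x_3'+x_3''y\big]}{q-1}.
\]
The numerator vanishes at $q=1$, so the coefficients of $\Phi$ lie in
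$\Z[q,t,y^{\pm1}]$. Let $\varepsilon_\gamma$ be the linear functional on
this ring given by
\[
\varepsilon_\gamma(q^it^jy^m)=\gamma i-2j+m+1 .
\]

\begin{theorem}\label{thm:gamma}
The structure constants of the rings $K(X(\gamma)^{[n]})$, for all $n$,
are given by
\[
\sum_{\boldsymbol\lambda,\boldsymbol\mu,\boldsymbol\nu}
C_{\boldsymbol\lambda\boldsymbol\mu}^{\boldsymbol\nu}\,
s^{(1)}_{\boldsymbol\nu}s^{(2)}_{\boldsymbol\lambda}
s^{(3)}_{\boldsymbol\mu}=\Exp\big(\varepsilon_\gamma\Phi\big).
\]
\end{theorem}

\begin{proof}
Let $U_i',U_i''$ be vector spaces whose characters are the alphabets
$x_i',x_i''$, taken finite but arbitrarily large. Put
\begin{align*}
F_1&=\big(U_1'\otimes\cO_\Sigma(-2)[1]\big)\oplus
\big(U_1''\otimes\cO_\Sigma(-1)\big),\\
F_i&=(U_i'\otimes\cO)\oplus(U_i''\otimes L),\qquad i=2,3.
\end{align*}
By Schur--Weyl duality,
$[F_i^{\boxtimes n}]=\sum s^{(i)}_{\boldsymbol\lambda}
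[e_{\boldsymbol\lambda}]$ for $i=2,3$. We have $H^*(X,F_1)=U_1'$ and
$H^*(X,F_1\otimes L)=U_1''$, both in degree zero. So
$H^*(X^n,e_{\boldsymbol\nu}\otimes F_1^{\boxtimes n})^{\fS_n}$ has
character $s^{(1)}_{\boldsymbol\nu}$. By \eqref{convolution} and
Proposition~\ref{prop:factor}, the left side of the theorem is the Euler
characteristic of
\[
\bigoplus_nH^*\big(X^N,\ \cL_n\otimes(F_1^{\boxtimes n}\boxtimes
F_2^{\boxtimes n}\boxtimes F_3^{\boxtimes n})\big)^{\Gamma}.
\]
By \eqref{Ln} and the K\"unneth formula, this is the graded symmetric
algebra on $\bigoplus_mH^*(X,Q_m)$, where
\[
Q_m=\big(\cM_m[1-m]\otimes F_1^{\otimes m}\otimes F_2^{\otimes m}
\otimes F_3^{\otimes m}\big)^{\fS_m^3}
\]
and tensor products are derived. It remains to show that
$\sum_m\chi(X,Q_m)=\varepsilon_\gamma\Phi$.

Let $\C^*$ scale the fibres of $X$. In $K_{\C^*}(\Sigma)$, let $y$, $q$
and $t$ be the classes of $\cO_\Sigma(1)$, the conormal bundle and the
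cotangent bundle. Then $F_1$ restricts to
$(1-q)(x_1''y^{-1}-x_1'y^{-2})$, and $F_i$ restricts to $x_i'+x_i''y$ for
$i=2,3$. By \eqref{FrobC}, $\sum_mQ_m$ restricts to $(1-q)\Phi$. For a
complex supported on $\Sigma$, the restriction to $\Sigma$ is $1-q$ times
the direct image on $\Pee^1$. The class $1-q$ is not a zero divisor,
since $\C^*$ acts nontrivially on the conormal bundle. So the direct
image of $\sum_mQ_m$ is $\Phi$. On forgetting $\C^*$ we have
$q=y^\gamma$ and $t=y^{-2}$, and $\chi(\Pee^1,-)$ becomes
$\varepsilon_\gamma$.
\end{proof}

The variety $X(\gamma)^{[n]}$ has a Bia\l ynicki-Birula decomposition
into affine cells, so the Chern character is a ring isomorphism from
$K(X(\gamma)^{[n]})\otimes\Q$ onto $H^*(X(\gamma)^{[n]},\Q)$. The
integers in Theorem~\ref{thm:gamma} are therefore also the structure
constants of the ordinary cup product in the basis
$\operatorname{ch}(\cP_{\boldsymbol\lambda})$.

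\end{document}
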